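\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\numberwithin{equation}{section}

\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\ze}{\zeta}
\newcommand{\te}{\theta}
\newcommand{\eps}{\varepsilon}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fB}{{\mathfrak B}}
\newcommand{\fX}{{\mathfrak X}}
\newcommand{\fZ}{{\mathfrak Z}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\sch}{{\mathsf s}}
\newcommand{\ii}{{\mathrm i}}
\newcommand{\Prob}{\operatorname{Prob}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
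\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[Painlev\'e equations for the Airy sheet]
{Painlev\'e equations of types $A$, $D$, $E$ for the Airy sheet}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the joint distribution of the Airy sheet at two starting points and two, three or four endpoints is governed by an analog of the second Painlev\'e equation with values in the Lie algebra $D_4$, $E_6$ or $E_8$, respectively. Every simply laced simple Lie algebra arises from a suitable configuration of points, and $A_1$ gives the formula of Tracy and Widom. In particular, all two-point distributions of the Airy sheet are expressed through solutions of ordinary differential equations. Before the limit, longest increasing subsequences in overlapping windows obey an analog of Painlev\'e III.

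The proof computes the distribution function as a Hilbert series and uses the result to solve a Riemann--Hilbert problem in the corresponding Lie group.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{s:intro}

\subsection{}
Take a Poisson process of unit intensity in the plane. For $x<y$ and $t>0$, let $L_t(x,y)$ be the largest number of its points in $[x,y]\times[0,t]$ that form a chain increasing in both coordinates. The subject of this paper is the joint distribution of these random variables for several overlapping windows $[x,y]$.

For a single window, $L_t(x,y)$ is the first row of a poissonized Plancherel partition, which is a limit of the first particle in the Charlier ensemble \cite{J}. Its distribution function is governed by the Painlev\'e III equation in $t$ \cite{TW2} and by the discrete Painlev\'e II equation in the threshold \cite{B}. Borodin and Boyarchenko \cite{BB} found Lax pairs and Painlev\'e recurrences for the first particle in many other discrete ensembles. In the scaling limit one gets the Tracy--Widom law and Painlev\'e II \cite{BDJ}, \cite{TW1}.

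The joint limit over all windows is the {\it Airy sheet} $\cS$ of \cite{DOV}, the building block of the directed landscape. Namely, by \cite[Theorem 1.7]{DV},
\begin{equation}\label{e:sheet}
T^{-1/3}\Bigl(L_T\bigl(2xT^{2/3},\,T+2yT^{2/3}\bigr)-2T-2(y-x)T^{2/3}\Bigr)
\longrightarrow\cS(x,y),\qquad T\to\infty,
\end{equation}
in the sense of finite-dimensional distributions. Each $\cS(x,y)+(y-x)^2$ has the GUE Tracy--Widom law. One would like to know whether the Painlev\'e description survives for joint distributions. For nested windows it does, since one is then dealing with the Airy process. We answer the question for configurations with windows that are not nested, including an arbitrary pair of windows.

\subsection{}\label{ss:setup}
Some definitions are needed to state the result. Fix real numbers $x_1>\dots>x_m$ and $y_1<\dots<y_n$, and order the pairs $(i,j)$ componentwise. A larger pair thus corresponds to a wider window. A {\it ladder} is a set
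\[
P=\{(i,j):\ 1\le i\le m,\ \ j_i^-\le j\le j_i^+\},
\]
where $1=j_1^-\le\dots\le j_m^-$, $j_1^+\le\dots\le j_m^+=n$, and $j_{i+1}^-\le j_i^+$. The main example is the full $m\times n$ grid. A {\it square} is a quadruple
\[
p=(i,j),\quad p'=(i+1,j),\quad p''=(i,j+1),\quad p^*=(i+1,j+1)
\]
of elements of $P$. For $p=(i,j)$ put $S_p=\cS(x_i,y_j)$ and $s_p=y_j-x_i$, and let
\[
F(r)=\Prob\{S_p\le r_p\text{ for all }p\in P\},\qquad r\in\bR^P.
\]
Two crossing chains can exchange their tails. Hence the array $(S_p)$ lies almost surely in the cone
\[
\cK=\{r\in\bR^P:\ r_p+r_{p^*}\le r_{p'}+r_{p''}\text{ for every square}\}.
\]

Let $Q$ be the lattice with basis $\{\al_p\}_{p\in P}$ and the symmetric bilinear form
\begin{equation}\label{e:gram}
(\al_p,\al_q)=\begin{cases}2,&p=q,\\ 1,&p<q\text{ or }q<p,\\ 0,&p,q\text{ incomparable}.\end{cases}
\end{equation}
We call $P$ a {\it Dynkin ladder} if this form is positive definite. Then $Q$ is the root lattice of a simple Lie algebra $\fg$ with Cartan subalgebra $\fh=Q\otimes\bC$. All simply laced types occur:
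\begin{equation}\label{e:table}
\begin{array}{l|l}
P&\fg\\ \hline
k\text{ elements, all comparable}&A_k\\
k\text{ elements, exactly one incomparable pair}&D_k\\
2\times2\text{ grid}&D_4\\
2\times3\text{ grid}&E_6\\
2\times4\text{ grid without }(1,4)&E_7\\
2\times4\text{ grid}&E_8
\end{array}
\end{equation}
The root vectors $E_\be\in\fg$ are normalized in \S\ref{s:roots}. Let $G$ be the adjoint group. We regard elements of $G$ and $\fg$ as matrices acting in $\fg$. An array $(v_p)_{p\in P}$ is identified with the vector $v\in\fh$ such that $(\al_p,v)=v_p$. In this way $r$, $s$, and the array $h=(1,\dots,1)$ become elements of $\fh$.

The relevant solution of our equation is singled out by a Riemann--Hilbert problem (RHP). Let $\Ga_p^\pm$ be the line $\operatorname{Re}\ze=-s_p\pm\eta_p$ oriented upward. Choose $\eta_p>0$ so that all these lines are distinct and, whenever $p<q$, both lines $\Ga_q^\pm$ lie to the left of both lines $\Ga_p^\pm$. Let $\Ga$ be their union, and put
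\begin{equation}\label{e:theta}
\te(\ze)=\tfrac13\ze^3h+\ze^2s-\ze r\ \in\fh .
\end{equation}
The problem is to find a holomorphic function $Y:\bC\setminus\Ga\to G$, with continuous boundary values $Y_+$ from the left and $Y_-$ from the right, such that
\begin{equation}\label{e:RHP}
\begin{gathered}
Y_+(\ze)=Y_-(\ze)\exp\bigl(e^{\pm(\al_p,\te(\ze))}E_{\pm\al_p}\bigr),\qquad\ze\in\Ga_p^\pm,\\
Y(\ze)=I+U\ze^{-1}+O(\ze^{-2}),\qquad\ze\to\infty,
\end{gathered}
\end{equation}
for some $U=U(r)\in\fg$.

\begin{thm}[Painlev\'e II of type $\fg$]\label{t:main}
Let $P$ be a Dynkin ladder.
\begin{enumerate}[(a)]
\item The restriction of $F$ to $\cK$ is positive and extends to an entire function. For every $r\in\cK$ the problem \eqref{e:RHP} has a unique solution, and
\begin{equation}\label{e:grad}
\partial_v\log F(r)=(v,U(r)),\qquad v\in\fh .
\end{equation}
\item For $r\in\cK$ the function $\tau\mapsto U(r+\tau h)$ is analytic on the whole real line and satisfies
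\begin{equation}\label{e:PII}
U''=2[s,U']+\bigl[\,U'+2[U,s]-r-\tau h,\ [U,h]\,\bigr].
\end{equation}
\item Along this solution $(h,U)'=-\frac12([U,h],[U,h])$, and
\begin{equation}\label{e:TW}
F(r)=\exp\Bigl(-\int_0^\infty\bigl(h,U(r+\tau h)\bigr)\,d\tau\Bigr).
\end{equation}
\end{enumerate}
\end{thm}

Here and below, derivatives of $F$ at points of $\cK$ are those of the entire extension. Formula \eqref{e:U} gives $U$, and hence the initial conditions for \eqref{e:PII} at any point, as a ratio of convergent series.

To illustrate the theorem, let $P$ be one point with $s=0$, so that $\fg=\mathfrak{sl}_2$. Then \eqref{e:RHP} is the familiar problem for the Hastings--McLeod function $q$, and $U=\kappa\al-q\,(E_\al+E_{-\al})$. Parts (b) and (c) become
\[
\kappa'=-q^2,\qquad q''=(r+\tau)q+2q^3,\qquad F(r)=\exp\Bigl(-\int_0^\infty\kappa\,d\tau\Bigr),
\]
which is the result of \cite{TW1}.

\subsection{}
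Two points of the Airy sheet either belong to a ladder of type $A$, or form the incomparable pair of a $2\times2$ grid. The second case is settled by the equation of type $D_4$.

\begin{cor}[Two-point distribution]\label{c:two}
Let $x_2<x_1$ and $y_1<y_2$. For $b,c,u\in\bR$ let $r^u$ be the array $(r_{11},r_{12},r_{21},r_{22})=(u,b,c,b+c-u)$, and let $\omega$ be the array $(1,0,0,0)$. Then
\[
\Prob\{\cS(x_1,y_2)\le b,\ \cS(x_2,y_1)\le c\}
=\int_{\bR}\bigl(\omega,U(r^u)\bigr)\,
e^{-\int_0^\infty(h,U(r^u+\tau h))\,d\tau}\,du,
\]
where $U$ is the $\mathfrak{so}_8$-valued function of Theorem \ref{t:main}.
\end{cor}

Proposition \ref{p:all} similarly recovers the whole joint law on the $2\times3$ and $2\times4$ grids, with no restriction on the thresholds.

There is also a result before the limit. Assume $x_1<y_1$, and for $p=(i,j)$ write $L_p=L_t(x_i,y_j)$ and $\ell_p=y_j-x_i$. Call an array $a$ {\it admissible} if it lies in $\cK\cap\bZ_{\ge0}^P$ and $a_p\le a_q$ for $p\le q$. Put
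\[
D(t)=\Prob\{L_p\le a_p\text{ for all }p\in P\}.
\]
Now let $\Ga_p^\pm$ be distinct counterclockwise circles centered at $0$. We require that $\Ga_p^-$ lie inside $\Ga_p^+$ and that, for $p<q$, both circles $\Ga_q^\pm$ lie inside both circles $\Ga_p^\pm$. Replace \eqref{e:theta} by
\begin{equation}\label{e:theta2}
\te(\ze)=\ze\ell-t\ze^{-1}h-a\log\ze .
\end{equation}

\begin{thm}[Painlev\'e III of type $\fg$]\label{t:poisson}
Let $P$ be a Dynkin ladder and let $a$ be admissible. With these contours and this $\te$, the problem \eqref{e:RHP} has a unique solution for every $t>0$. With dots denoting $t$-derivatives,
\begin{equation}\label{e:PIII}
t\,\ddot U=\bigl[\,[U,\ell]-a,\ \dot U-h\,\bigr],\qquad
t\,\frac{d}{dt}\log D(t)=-(\ell,U).
\end{equation}
\end{thm}

\subsection{}
The root system is not put into the problem by hand: by \eqref{e:gram} it records which pairs of paths are forced to meet. The hypothesis of definiteness is essential for our method. It fails for the $3\times3$ and $2\times5$ grids, and we make no claim about these or larger grids; see subsection \ref{ss:remarks}.

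The closest earlier results that we know are the following.
\begin{itemize}
\item Differential equations for the Airy process were found in \cite{TW3} and \cite{AvM}, and a Riemann--Hilbert problem in \cite{BC}. By the shift invariance of \cite{BGW} (see also \cite{Da}, \cite{Gal}), they apply to totally ordered sets of points of the Airy sheet. Type $A$ of Theorem \ref{t:main} is therefore essentially known. Types $D$ and $E$ involve paths that need not meet, and shift invariance does not reduce them to the Airy process.
\item For thresholds of the form $r_{ij}=f_i+g_j$, where all inequalities defining $\cK$ are equalities, $F(r)$ is a transition probability of the KPZ fixed point. Integrable equations for the KPZ fixed point and its discretizations were obtained in \cite{QR}, \cite{BPS}, \cite{Ro}.
\item The Airy sheet is described as a functional of the Airy line ensemble in \cite{DOV}, \cite{DV}, \cite{DS}. These descriptions are of a different nature and do not provide differential equations.
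\end{itemize}

\subsection{}
Our argument has two halves. In the first, $D(t)$ is identified with the Hilbert series of a variety of matrices with rank conditions on intervals of columns, and then rewritten as a Coulomb gas with charges $\pm\al_p$. The link between increasing chains and minors is due to Sturmfels \cite{St}, and these varieties were studied by Knutson \cite{Kn1}, \cite{Kn2} and Seccia \cite{Se}. We use Kempf's method \cite{Kem} and the Borodin--Okounkov expansion \cite{BO}, \cite{Ok}. Coulomb gases with root charges are familiar from conformal matrix models \cite{KM}.

In the second half we insert one more charge into the gas. The result turns out to be the logarithmic derivative $Y^{-1}Y_\ze$ of the solution of \eqref{e:RHP}. This is suggested by the vertex operators of Frenkel and Kac \cite{FK} and by the work of Sato, Miwa and Jimbo \cite{SMJ}, but the proof uses only residues. Equations \eqref{e:PII} and \eqref{e:PIII} then follow as compatibility conditions of Lax pairs; for isomonodromy in general Lie groups see \cite{Boa}.

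In \S\ref{s:roots} we introduce $\fg$ and the Coulomb series. In \S\ref{s:rank} we compute the Hilbert series. In \S\ref{s:series} we identify $D$ and $F$ with Coulomb series. In \S\ref{s:RHP} we solve the RHP. In \S\ref{s:Lax} we derive the Lax pairs and prove Theorems \ref{t:main} and \ref{t:poisson}. In \S\ref{s:appl} we treat thresholds outside $\cK$.

\subsection{}
We use the notation of alphabets for symmetric functions. An alphabet $X$ is given by its power sums $\mathsf p_k(X)$, with $\mathsf p_k(X\pm X')=\mathsf p_k(X)\pm\mathsf p_k(X')$ and $\mathsf p_k(XX')=\mathsf p_k(X)\mathsf p_k(X')$. Complete homogeneous and Schur functions are denoted by $\mathsf h_k$ and $\sch_\la$, and
\[
H(X)=\sum_{k\ge0}\mathsf h_k(X)=\exp\sum_{k\ge1}\frac{\mathsf p_k(X)}k,\qquad
H(XX')=\sum_\la\sch_\la(X)\sch_\la(X').
\]
For $k\ge0$, the operator $\Pi_k$ fixes $\sch_\la$ if $\la$ has at most $k$ rows and annihilates it otherwise.

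Two properties of a ladder will be used without comment. Its order is generated by unit steps inside $P$. If $(i+1,j)$ and $(i,j+1)$ belong to $P$, then so does the whole square.

\section{Root systems and Coulomb series}\label{s:roots}

\subsection{}
From now on $P$ is a Dynkin ladder. The lattice $Q$ is positive definite and generated by vectors of square length $2$. It is irreducible, because $\al_{mn}$ is not orthogonal to any $\al_p$. Hence it is a root lattice of type $A$, $D$ or $E$, whose roots are the $\be\in Q$ with $(\be,\be)=2$.

Let us verify \eqref{e:table}, using orthonormal vectors $e_0,e_1,\dots$. For a totally ordered ladder take the vectors $e_0-e_l$, $1\le l\le k$. If there is exactly one incomparable pair, assign $e_0\pm e_1$ to it and $e_0+e_l$, $2\le l\le k-1$, to the other elements. These vectors generate $A_k$ and $D_k$. For the $2\times4$ grid take $\al_{2j}=e_0+e_j$, $\al_{11}=e_0+e_5$ and, in the coordinates $e_0,\dots,e_7$,
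\begin{gather*}
\al_{12}=\tfrac12(1,-1,1,1,1,1,-1,1),\qquad
\al_{13}=\tfrac12(1,-1,-1,1,1,1,1,1),\\
\al_{14}=\tfrac12(1,-1,-1,-1,1,1,-1,1).
\end{gather*}
These eight vectors are linearly independent and satisfy \eqref{e:gram}. The last three ladders in \eqref{e:table} have ranks $6,7,8$ and Gram determinants $3,2,1$, which identifies their types.

Let $\eps:Q\times Q\to\{\pm1\}$ be the bimultiplicative function with $\eps(\al_p,\al_q)=-1$ if and only if $p\le q$. Then
\begin{equation}\label{e:eps}
\eps(\be,\ga)\eps(\ga,\be)=(-1)^{(\be,\ga)},\qquad\eps(\be,\be)=(-1)^{(\be,\be)/2}.
\end{equation}
By \cite[\S7.8]{Kac}, the simple Lie algebra $\fg=\fh\oplus\bigoplus_\be\bC E_\be$ is given by $[\fh,\fh]=0$ and
\begin{equation}\label{e:bracket}
[v,E_\be]=(v,\be)E_\be,\qquad[E_\be,E_{-\be}]=-\be,\qquad
[E_\be,E_\ga]=\eps(\be,\ga)E_{\be+\ga}\ \text{ if }(\be,\ga)=-1,
\end{equation}
with $[E_\be,E_\ga]=0$ if $(\be,\ga)\ge0$. The form on $\fh$ extends to an invariant form on $\fg$ by $(\fh,E_\be)=0$ and $(E_\be,E_\ga)=-\de_{\be,-\ga}$.

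\subsection{}
A {\it configuration} $\mathbf u$ is a finite list of points $u_1,\dots,u_N\in\bC$ carrying roots $\ga_1,\dots,\ga_N$. Its {\it charge} is $\sum\ga_i$. Put
\[
\Phi(\mathbf u)=\prod_{i<j}\eps(\ga_i,\ga_j)\,(u_i-u_j)^{(\ga_i,\ga_j)}.
\]
By \eqref{e:eps} this does not depend on the order of the list. The next estimate uses Onsager's device of smearing the charges \cite{On}.

\begin{lem}\label{l:onsager}
Suppose that $\mathbf u$ has charge $0$ and that $|u_i-u_j|\ge2\de$ whenever $\ga_i\ne\ga_j$. Then $|\Phi(\mathbf u)|\le\de^{-N}$.
\end{lem}
\begin{proof}
Let $\nu_i$ be the uniform probability measure on the circle of radius $\de$ around $u_i$, and let $I_{ij}=\iint\log|z-w|\,\nu_i(dz)\nu_j(dw)$. Then $I_{ii}=\log\de$ and $I_{ij}\ge\log|u_i-u_j|$, with equality if $\ga_i\ne\ga_j$. If $\ga_i=\ga_j$, the exponent $(\ga_i,\ga_j)$ is positive. Therefore
\[
2\log|\Phi(\mathbf u)|+2N\log\de\le\sum_{i,j}(\ga_i,\ga_j)I_{ij}.
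\]
In an orthonormal basis of $Q\otimes\bR$, each coordinate $\nu$ of $\sum\ga_i\nu_i$ is a real measure of total mass zero, so $\iint\log|z-w|\,\nu(dz)\nu(dw)\le0$. The right-hand side above is the sum of these integrals.
\end{proof}

We treat two settings in parallel: lines with the function \eqref{e:theta}, and circles with the function \eqref{e:theta2}. In a {\it configuration on $\Ga$}, the points of $\Ga_p^\pm$ carry the root $\pm\al_p$. Fix $\de>0$ such that distinct contours are at least $2\de$ apart, and write $\|\mathbf u\|=1+\sum|u_i|$. We denote by $(\ga,\ze)\cup\mathbf u$ the configuration with an extra point $\ze$ carrying the root $\ga$.

\begin{lem}\label{l:charged}
Let $\mathbf u$ be a configuration on $\Ga$ whose charge $\be$ is a root. Let $|\ze|\ge1$ and $\operatorname{dist}(\ze,\Ga)\ge2\de$. Then, with $C$ independent of $\mathbf u$ and $\ze$,
\[
|\Phi(\mathbf u)|\le C^{N+1}\|\mathbf u\|^2,\qquad
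\bigl|\Phi\bigl((-\be,\ze)\cup\mathbf u\bigr)+\ze^{-2}\Phi(\mathbf u)\bigr|
\le C^{N+1}\|\mathbf u\|^3|\ze|^{-3}.
\]
\end{lem}
\begin{proof}
We have
\[
\Phi\bigl((-\be,\ze)\cup\mathbf u\bigr)=-\ze^{-2}\,\Phi(\mathbf u)\prod_i(1-u_i/\ze)^{-(\be,\ga_i)},
\]
and the left-hand side is at most $\de^{-N-1}$ in modulus by Lemma \ref{l:onsager}. Since $|(\be,\ga_i)|\le2$, for $|\ze|\ge2\|\mathbf u\|$ the product is $\exp O(\|\mathbf u\|/|\ze|)$ with an absolute constant. Taking for $\ze$ a large fixed real multiple of $\|\mathbf u\|$ gives the first bound. The second follows for $|\ze|\ge2\|\mathbf u\|$. For $|\ze|<2\|\mathbf u\|$ each of its two terms satisfies it separately.
\end{proof}

\subsection{}
Let $\mu$ be the complex measure on $\Ga$ equal to $e^{\pm(\al_p,\te(u))}\,du/2\pi\ii$ on $\Ga_p^\pm$. For a function $\phi$ of configurations and $\be\in Q$ write
\[
\int_\be\phi=\sum_{N\ge0}\frac1{N!}\int_{\{\mathbf u\in\Ga^N\text{ of charge }\be\}}
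\phi(\mathbf u)\,\mu(du_1)\cdots\mu(du_N).
\]
When $\be$ is zero or a root, define the {\it Coulomb series}
\begin{equation}\label{e:Fbeta}
F_\be=\int_\be\Phi .
\end{equation}
The density of $\mu$ has Gaussian decay on the lines, because $(\al_p,\te(u))$ differs from $(u+s_p)^3/3$ by a linear function. By Lemmas \ref{l:onsager} and \ref{l:charged}, the $N$th term of \eqref{e:Fbeta} is $O(C^N/N!)$. Hence $F_\be$ is an entire function of $r$ for lines, and of $(\ell,t)$ for circles. By Cauchy's theorem it does not change when a line is slightly translated or a circle is slightly dilated.

\section{Increasing chains and rank varieties}\label{s:rank}

\subsection{}
In this section $x_1<y_1$ and $a$ is admissible. The points $x_i,y_j$ cut $[x_m,y_n]$ into $m+n-1$ {\it pieces}. For each piece there is a smallest $p\in P$ whose window contains it, and we say that the piece {\it belongs to} $p$. Give each piece its own alphabet, and let $X_p$ be the sum of the alphabets of the pieces belonging to $p$ (possibly $X_p=0$). Take further alphabets $B$ and $A_p$, $p\in P$, and put
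\[
\widehat A_p=\begin{cases}
A_{p'}+A_{p''}-A_{p^*},&p\text{ is the bottom of a square},\\
A_q,&q\text{ is the only element covering }p,\\
B,&p=(m,n).
\end{cases}
\]
Start with $\prod_pH(X_pA_p)$ and go through $P$ in lexicographic order. At {\it step $p$}, apply $\Pi_{a_p}$ in the alphabet $A_p$ and then substitute $\widehat A_p$ for $A_p$. The result is a formal series $Z$ in the alphabets of the pieces and in $B$.

The {\it Plancherel specialization} sends $\mathsf p_1$ of the alphabet of a piece to the length of that piece, $\mathsf p_1(B)$ to $t$, and all higher power sums to zero.

\begin{thm}[Hilbert series]\label{t:hilbert}
The Plancherel specialization of $Z$ equals $e^{t\ell_{mn}}D(t)$.
\end{thm}

The rest of the section is devoted to the proof.

\subsection{}
Fix $d>a_{mn}$. Consider matrices with $d$ rows and $M=(m+n-1)(d+1)$ columns. Assign $d+1$ consecutive columns to each piece, from left to right, so that each $p\in P$ determines an interval of columns, also called its window. Let $\fX$ be the reduced variety of matrices whose window $p$ has rank at most $a_p$ for every $p$. Grade $\bC[\fX]$ by rows and columns. The row variables form the alphabet $B$, and the column variables of a piece form the alphabet of that piece.

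\begin{lem}\label{l:grobner}
The Hilbert series of $\bC[\fX]$ is the generating function of the matrices with entries in $\bZ_{\ge0}$ that have, for each $p$, no chain of $a_p+1$ nonzero entries in window $p$ with strictly increasing row and column indices.
\end{lem}
\begin{proof}
Use a term order in which the leading term of each minor is its main diagonal. The minors of a given size of a generic matrix form a Gr\"obner basis \cite{St}. For a sum of ideals of minors, each taken in an interval of adjacent columns, the union of their Gr\"obner bases is a Gr\"obner basis \cite[Corollary 2.4]{Se}. So the initial ideal of the ideal generated by our minors is generated by the forbidden chains. It is squarefree, hence the ideal is radical, and the standard monomials form a basis of $\bC[\fX]$.
\end{proof}

For a final segment $I$ of $P$ in the lexicographic order, let $\fB_I$ be the scheme of families of subspaces $W_p\subset\bC^d$, $p\in I$, with $\dim W_p=a_p$ and $W_p\subset W_q$ for $p\le q$. Choose the subspaces for $i=m,m-1,\dots$, and for each $i$ in the order of increasing $j$. Then $W_{ij}$ is an arbitrary subspace of dimension $a_{ij}$ between two known ones. The lower one is $W_{i,j-1}$, or $0$ if $(i,j-1)\notin I$. The upper one is $W_{i+1,\max(j,j_{i+1}^-)}$, or $\bC^d$ if $i=m$. Thus $\fB_I$ is a tower of Grassmann bundles. In particular it is smooth, projective and irreducible.

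Let $\fZ$ be the vector bundle over $\fB_P$ whose fiber consists of the matrices such that the columns of a piece belonging to $p$ lie in $W_p$. Forgetting the subspaces gives a proper morphism $\fZ\to\fX$.

\begin{lem}\label{l:resolution}
The variety $\fX$ is irreducible and has rational singularities, and $\fZ\to\fX$ is birational.
\end{lem}
\begin{proof}
Given a matrix in $\fX$, choose the $W_p$ from the top of $P$ down. The space $W_p$ has to contain the span of window $p$, of dimension at most $a_p$, and to lie in $W_q$ for each $q$ covering $p$. This is possible, since in a square
\[
\dim(W_{p'}\cap W_{p''})\ge a_{p'}+a_{p''}-a_{p^*}\ge a_p .
\]
Hence $\fZ\to\fX$ is onto and $\fX$ is irreducible.

The morphism is invertible over the open set where all the ranks equal $a_p$, so we must show that this set is nonempty. The ladder can be enlarged to the full grid by repeatedly adding the missing element $p'$ or $p''$ of a square. Defining the new value of $a$ by $a_p+a_{p^*}=a_{p'}+a_{p''}$ preserves admissibility. So assume that $P$ is the full grid. Call $[x_i,x_{i-1}]$ the left piece $i$, and $[y_{j-1},y_j]$ the right piece $j$. For $i,j\ge2$ place distinct basis vectors of $\bC^d$ as columns in the following way:
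\begin{itemize}
\item $a_{11}$ vectors in the central piece $[x_1,y_1]$;
\item $a_{i-1,j}+a_{i,j-1}-a_{ij}-a_{i-1,j-1}$ vectors in both the left piece $i$ and the right piece $j$;
\item $a_{in}-a_{i-1,n}$ vectors in the left piece $i$ only, and $a_{mj}-a_{m,j-1}$ vectors in the right piece $j$ only.
\end{itemize}
Let the other columns be zero. By telescoping, window $(i,j)$ misses exactly $a_{mn}-a_{ij}$ of these vectors, and their total number is $a_{mn}$. So its rank is $a_{ij}$.

For the singularities we compare $\fX$ with a Schubert variety, following the idea of \cite{Kn2}. Consider the variety of flags $\Lambda_1\subset\dots\subset\Lambda_M$ in $\bC^M\oplus\bC^d$ with $\dim\Lambda_k=k$. For a matrix $\phi:\bC^M\to\bC^d$, let $\Lambda_k(\phi)$ be its graph over the span of the last $k$ basis vectors. Let $\mathcal N\subset GL_M$ be the group of upper unitriangular matrices, acting on the first summand. The map $(g,\phi)\mapsto g\Lambda(\phi)$ is an isomorphism onto the open set of flags whose projection to $\bC^M$ is a complete flag opposite to the standard flag $\bC^1\subset\dots\subset\bC^M$.

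The intersection $\Lambda_{M-k+1}(\phi)\cap\bC^l$ is the kernel of the submatrix with columns $k,\dots,l$. So the rank conditions are lower bounds on dimensions of such intersections. These bounds define a closed set stable under a Borel subgroup of $GL_{M+d}$ containing $\mathcal N$, that is, a union of Schubert varieties. Thus $\mathcal N\times\fX$ is an open subset of such a union. Being irreducible, it is open in a single Schubert variety. Schubert varieties are normal and have rational singularities \cite[Chapter 3]{BK}, and so does $\fX$.
\end{proof}

By Lemma \ref{l:resolution}, $H^0(\fZ,\mathcal O)=\bC[\fX]$ and the higher cohomology vanishes. Therefore the Hilbert series of $\bC[\fX]$ equals the torus-equivariant Euler characteristic
\begin{equation}\label{e:euler}
\chi\Bigl(\fB_P,\ \prod_pH(X_pW_p^\vee)\Bigr).
\end{equation}
Here $W_p^\vee$ is the dual of the tautological bundle, regarded as the alphabet of its Chern roots in $K$-theory.

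\subsection{}
We compute \eqref{e:euler} by forgetting one subspace at a time. The following form of Bott's theorem is where $a\in\cK$ is used again.

\begin{lem}\label{l:bott}
Let $V$, $R$ be vector bundles with $\operatorname{rk}R\le\operatorname{rk}V-k$. Let $\pi$ be the projection of the Grassmann bundle of $k$-planes $W\subset V$. If $\la$ has at most $k$ rows, then in $K$-theory
\[
\pi_*\Bigl(\sch_\la(W^\vee)\sum_i(-1)^i\textstyle\bigwedge^i(W\otimes R^\vee)\Bigr)=\sch_\la(V^\vee-R^\vee).
\]
\end{lem}
\begin{proof}
Let $v_j$ and $\rho_l$ be the Chern roots of $V^\vee$ and $R^\vee$. By the localization formula the left-hand side is
\begin{equation}\label{e:loc}
\sum_{|J|=k}\sch_\la(v_J)\prod_{j\in J}\frac{\prod_l(1-\rho_l/v_j)}{\prod_{i\notin J}(1-v_i/v_j)} .
\end{equation}
The function $g(z)=\prod_l(1-\rho_l/z)/\prod_i(1-v_i/z)$ has the expansion $\sum_N\mathsf h_N(V^\vee-R^\vee)z^{-N}$ at infinity and vanishes to order at least $k$ at $0$. Summing the residues of $z^{N-1}g(z)$, we get for all $N\ge1-k$
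\[
\mathsf h_N(V^\vee-R^\vee)=\sum_jc_jv_j^N,\qquad
c_j=\frac{\prod_l(1-\rho_l/v_j)}{\prod_{i\ne j}(1-v_i/v_j)} .
\]
Substitute this in the $k\times k$ Jacobi--Trudi determinant $\det[\mathsf h_{\la_i-i+j}]$. The Cauchy--Binet formula gives
\[
\sch_\la(V^\vee-R^\vee)=\sum_{|J|=k}\sch_\la(v_J)\prod_{j\in J}c_j\prod_{i,j\in J,\ i\ne j}(1-v_i/v_j),
\]
which is \eqref{e:loc}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:hilbert}]
Let $p$ be the first element of a final segment $I$, and let $I'=I\setminus\{p\}$. We claim that for any symmetric function $f$ the push-forward of $f(W_p^\vee)$ under $\fB_I\to\fB_{I'}$ is $(\Pi_{a_p}f)(\widehat A_p)$, evaluated at $A_q=W_q^\vee$ and $B=(\bC^d)^\vee$. Since $W_p$ has rank $a_p$, it suffices to take $f=\sch_\la$ with at most $a_p$ rows.

If $p$ is not the bottom of a square, the map is a Grassmann bundle and Lemma \ref{l:bott} applies with $R=0$. Otherwise put $R=W_{p^*}/W_{p''}$. Inside the Grassmann bundle of $a_p$-planes $W_p\subset W_{p'}$ over $\fB_{I'}$, the scheme $\fB_I$ is the zero scheme of the natural map $W_p\to R$. The description as a tower gives
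\[
\dim\fB_I-\dim\fB_{I'}=a_p(a_{p'}-a_p)-a_p(a_{p^*}-a_{p''}).
\]
So the zero scheme has the expected codimension, and its structure sheaf is resolved by the Koszul complex $\bigwedge^\bullet(W_p\otimes R^\vee)$. Since $\operatorname{rk}R=a_{p^*}-a_{p''}\le a_{p'}-a_p$, Lemma \ref{l:bott} proves the claim.

By the claim and the projection formula, \eqref{e:euler} equals $Z$ evaluated at our finite alphabets. Note that $Z$ does not depend on $d$, and that $d$ may be arbitrarily large. Take a squarefree monomial with $N_c$ variables from the piece $c$ and $N=\sum N_c$ variables from $B$. By Lemma \ref{l:grobner}, its coefficient in $Z$ is the number of $N\times N$ permutation matrices without forbidden chains. This is $N!$ times the conditional probability of $\{L_p\le a_p\ \forall p\}$, given that there are $N_c$ Poisson points above each piece $c$. The Plancherel specialization of $Z$ is the sum of these coefficients with the weights $(t^N/N!)\prod_c|c|^{N_c}/N_c!$, where $|c|$ is the length of $c$. This sum is $e^{t\ell_{mn}}D(t)$.
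\end{proof}

\section{Distribution functions as Coulomb series}\label{s:series}

\subsection{}
Given $z_1,\dots,z_k$ and $w_1,\dots,w_k$, form the alphabets $\Xi=\sum z_i-\sum w_i$ and $\Xi^\vee=\sum z_i^{-1}-\sum w_i^{-1}$. For an integer $b\ge0$ and a symmetric function $f$ put
\begin{equation}\label{e:Pi}
(\Pi_{b,k}f)(A)=\frac{(-1)^k}{(k!)^2}\oint\!\cdots\!\oint
f(A-\Xi)\,H(A\Xi^\vee)\det\Bigl[\frac1{z_i-w_j}\Bigr]^2
\prod_{i=1}^k\frac{w_i^b}{z_i^b}\,\frac{dz_i\,dw_i}{(2\pi\ii)^2}.
\end{equation}
The $z_i$ run over a circle centered at $0$ and the $w_i$ over a smaller one. The factor $H(A\Xi^\vee)$ is a formal series in $A$. The next lemma is a form of the identity of \cite{BO}.

\begin{lem}\label{l:BO}
The operators $\Pi_{b,k}$ preserve the degree, and $\Pi_b=\sum_{k\ge0}\Pi_{b,k}$. In each degree the sum is finite.
\end{lem}
\begin{proof}
Let $\la'$ be the partition conjugate to $\la$. By Okounkov's theorem \cite{Ok}, under the formal weights $\sch_\la(X)\sch_\la(A)/H(XA)$ the set $\{\la'_l-l\}_{l\ge1}$ is determinantal with kernel
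\[
K(i,j)=\oint\!\!\oint_{|z|>|w|}\frac{H(A/z)H(Xw)}{H(Xz)H(A/w)}\,
\frac{z^{-i-1}w^j}{z-w}\,\frac{dz\,dw}{(2\pi\ii)^2}.
\]
Sum the $k$-point correlation function over all arguments $\ge b$, using $\sum_{i\ge b}z^{-i-1}w^i=(w/z)^b/(z-w)$, and symmetrize in the $w$'s. Comparing with \eqref{e:Pi} we get
\[
\Pi_{b,k}H(XA)=\sum_\la(-1)^k\binom{\nu(\la)}k\sch_\la(X)\sch_\la(A),\qquad
\nu(\la)=\#\{l:\la'_l-l\ge b\}.
\]
So $\Pi_{b,k}\sch_\la=(-1)^k\binom{\nu(\la)}k\sch_\la$. Finally, $\nu(\la)=0$ exactly when $\la$ has at most $b$ rows.
\end{proof}

\begin{prop}\label{p:D}
For admissible $a$ we have $D(t)=F_0$, where $F_0$ is the series \eqref{e:Fbeta} for circles.
\end{prop}
\begin{proof}
For $\mathbf k=(k_p)\in\bZ_{\ge0}^P$, define $Z_{\mathbf k}$ in the same way as $Z$, with $\Pi_{a_p,k_p}$ in place of $\Pi_{a_p}$. Then $Z=\sum Z_{\mathbf k}$, and the sum is finite in each degree. At step $p$ integrate over $\Ga_p^+$ and $\Ga_p^-$, and denote the alphabet $\Xi$ by $\Xi_p$.

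All the substitutions are linear in the alphabets. By induction, just before step $q$ the integrand depends on $A_q$ only through a factor $H(X'_qA_q)$, where $X'_q$ involves none of the $A$'s. Step $q$ replaces this factor by
\[
H(-X'_q\Xi_q)\,H(C_q\widehat A_q),\qquad C_q=X'_q+\Xi_q^\vee .
\]
Hence $X'_q$ is $X_q$ plus the sum of $C_p$ over the elements $p$ covered by $q$, minus $C_p$ if $q=p^*$ is the top of a square. In a square, the sets of elements $\le p'$ and $\le p''$ have as their union the set of elements $<p^*$, and as their intersection the set of elements $\le p$. Induction now gives
\[
X'_q=\sum_{p\le q}X_p+\sum_{p<q}\Xi_p^\vee .
\]
For $p<q$ the series $H(-\Xi_p^\vee\Xi_q)$ converges uniformly on our circles, which justifies the computation. It equals $\prod(u-u')^{(\ga,\ga')}$, where $u$ runs over the variables of step $p$, $u'$ runs over those of step $q$, and $\ga,\ga'$ are their roots.

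The final integrand contains $H(C_{mn}B)\prod_qH(-X'_q\Xi_q)$. Under the Plancherel specialization, its remaining factors give $e^{t\ell_{mn}}$ and, for each pair $z_i,w_i$ of step $q$, the factor $\exp(t/z_i-\ell_qz_i)/\exp(t/w_i-\ell_qw_i)$. Change the signs of all the variables. Together with $(w_i/z_i)^{a_q}$, these factors become the densities of $\mu$.

The squared Cauchy determinant in \eqref{e:Pi} is $\prod(u-u')^{(\ga,\ga')}$ over the pairs of variables of one step. If all the variables are listed in consecutive pairs $z_i,w_i$, then the product of the signs $\eps$ in $\Phi$ is $(-1)^{\sum k_p}$. Since the $\al_p$ are linearly independent, a configuration on $\Ga$ has charge zero exactly when it has equally many points on $\Ga_p^+$ and $\Ga_p^-$ for each $p$. Thus $e^{-t\ell_{mn}}Z_{\mathbf k}$ is the part of $F_0$ with $k_p$ points on each of these circles.

The series $F_0$ converges locally uniformly in $t\in\bC$, so it can be summed coefficientwise in $t$. It remains to apply Theorem \ref{t:hilbert}.
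\end{proof}

\subsection{}
We now pass to the limit.

\begin{prop}\label{p:F}
For $r\in\cK$ we have $F(r)=F_0>0$, where $F_0$ is the series \eqref{e:Fbeta} for lines.
\end{prop}
\begin{proof}
The events $\{L_p\le a_p\}$ are decreasing functions of the Poisson configuration. The Harris inequality and \eqref{e:sheet} give $F(r)\ge\prod_p\Prob\{S_p\le r_p\}>0$.

Both $F$ and $F_0$ are continuous, and the array $r_{ij}=-ij$ is an interior point of $\cK$. So it is enough to prove the equality in the interior of $\cK$. Put $\epsilon=T^{-1/3}$ and
\[
t=T,\qquad\ell_p=T+2s_pT^{2/3},\qquad a_p=\lfloor2T+2s_pT^{2/3}+r_pT^{1/3}\rfloor .
\]
Since $s_p+s_{p^*}=s_{p'}+s_{p''}$, and $s_p<s_q$ for $p<q$, the array $a$ is admissible for large $T$. By \eqref{e:sheet}, $D(T)\to F(r)$.

In Proposition \ref{p:D} take the radii $R_p^\pm=(T/\ell_p)^{1/2}e^{\pm\epsilon\eta_p}$. Write $u=R_p^\pm e^{\ii\epsilon v}$ with $|v|\le\pi/\epsilon$. For fixed $v$,
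\[
(u-1)/\epsilon\longrightarrow\ze=-s_p\pm\eta_p+\ii v .
\]
For large $T$ the circles are correctly nested, and their images under $u\mapsto(u-1)/\epsilon$ stay a fixed distance apart. In a configuration of charge zero $\sum_{i<j}(\ga_i,\ga_j)=-N$, so this map preserves $\Phi\,du_1\cdots du_N$. By Lemma \ref{l:onsager}, the rescaled $\Phi$ is bounded by $C^N$ uniformly in $T$.

Let $g_p(u)=u^{-a_p}e^{\ell_pu-T/u}$. We may divide $g_p$ by $g_p(1)$ without changing $F_0$. Taylor's formula gives, locally uniformly in $\ze$,
\[
g_p(e^{\epsilon\ze})/g_p(1)\longrightarrow\exp\bigl(\ze^3/3+s_p\ze^2-r_p\ze\bigr).
\]
Moreover, on the circle of radius $R_p^\pm$,
\[
\bigl|g_p(u)/g_p(R_p^\pm)\bigr|^{\pm1}
=\exp\bigl(-2\sqrt{T\ell_p}\,\sinh(\epsilon\eta_p)\,(1-\cos\epsilon v)\bigr)\le e^{-cv^2},
\]
with $c>0$ independent of $T$. Dominated convergence, in the integrals and in the sum over $N$, completes the proof.
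\end{proof}

\section{Solution of the Riemann--Hilbert problem}\label{s:RHP}

\subsection{}
This section applies to both lines and circles, with arbitrary complex $r$ in the first case and arbitrary complex $\ell,t$ in the second. For $v\in\fh$, let $\partial_v$ denote the derivative at $\epsilon=0$ under the change $\te(\ze)\mapsto\te(\ze)-\epsilon\ze v$. For lines this is the derivative in $r$ in the direction $v$. For circles it is the derivative in $\ell$ in the direction $-v$.

\begin{thm}[Solution of the RHP]\label{t:RHP}
If $F_0\ne0$, then the problem \eqref{e:RHP} has a unique solution. Its coefficient $U$ is determined by
\begin{equation}\label{e:U}
(U,v)=\partial_vF_0/F_0\quad(v\in\fh),\qquad
(U,E_{-\be})=F_\be/F_0\quad(\be\text{ a root}).
\end{equation}
The solution extends holomorphically across $\Ga$ from either side, and $Y^{-1}Y_\ze=O(\ze^{-2})$. It depends holomorphically on the parameters, and the estimates at infinity are locally uniform in them.
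\end{thm}

We first construct the function that will be $Y^{-1}Y_\ze$. For $X\in\fg\oplus\bC\mathbf 1$ and $\ze\notin\Ga$, define $\langle X\rangle(\ze)$, linearly in $X$, by
\begin{equation}\label{e:insert}
\langle\mathbf 1\rangle=\int_0\Phi(\mathbf u),\qquad
\langle v\rangle=\int_0\Phi(\mathbf u)\sum_i\frac{(v,\ga_i)}{\ze-u_i},\qquad
\langle E_\ga\rangle=\int_{-\ga}\Phi\bigl((\ga,\ze)\cup\mathbf u\bigr).
\end{equation}
We call the integrands the {\it insertions} of $\mathbf 1$, $v$ and $E_\ga$. Define $J(\ze)\in\fg$ by
\[
(J(\ze),X)=\langle X\rangle(\ze)/F_0,\qquad X\in\fg .
\]

\begin{lem}\label{l:asymp}
On each component of $\bC\setminus\Ga$ the function $J$ is holomorphic and extends holomorphically to a neighborhood of the closure. With $U$ defined by \eqref{e:U},
\[
J(\ze)=-U\ze^{-2}+O(\ze^{-3}),\qquad\ze\to\infty,
\]
uniformly up to $\Ga$ and locally uniformly in the parameters.
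\end{lem}
\begin{proof}
Given a component, move the contours bounding it slightly away from it. This changes neither \eqref{e:insert} nor $F_\be$. After decreasing $\de$, we may assume that $\operatorname{dist}(\ze,\Ga)\ge2\de$ on a neighborhood of the closure of the component. Lemma \ref{l:onsager} then gives uniform convergence of \eqref{e:insert}, hence holomorphy.

Lemma \ref{l:charged} and the inequality $\|\mathbf u\|\le\prod(1+|u_i|)$ give $\langle E_{-\be}\rangle=-F_\be\ze^{-2}+O(\ze^{-3})$. For a configuration of charge zero,
\[
\sum_i\frac{(v,\ga_i)}{\ze-u_i}=\frac1{\ze^2}\sum_i(v,\ga_i)u_i
+\frac1{\ze^2}\sum_i\frac{(v,\ga_i)u_i^2}{\ze-u_i},
\]
and $|\ze-u_i|^{-1}\le C(1+|u_i|)/|\ze|$. Hence $\langle v\rangle=-\ze^{-2}\partial_vF_0+O(\ze^{-3})$.
\end{proof}

\subsection{}
The next lemma is the point where the Lie algebra appears.

\begin{lem}\label{l:jump}
Let $\al=\pm\al_p$, $f=e^{(\al,\te)}$ and $g=\exp(fE_\al)$. On $\Ga_p^\pm$ we have
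\begin{equation}\label{e:Jjump}
J_+=g^{-1}J_-\,g+g^{-1}g_\ze .
\end{equation}
\end{lem}
\begin{proof}
Define a nilpotent linear operator $\cD$ in $\fg\oplus\bC\mathbf 1$ by $\cD\mathbf 1=0$ and
\[
\cD X=f(\ze)\,[E_\al,X]+f'(\ze)\,(E_\al,X)\,\mathbf 1,\qquad X\in\fg .
\]
Consider the insertion of $X$ in a configuration $(\al,u)\cup\mathbf u$, multiplied by $f(u)$. We claim that its residue at $u=\ze$ is the insertion of $\cD X$ in $\mathbf u$. For $X=\mathbf 1$ there is no pole. The other cases are checked against \eqref{e:bracket} as follows.

If $X=v\in\fh$, the residue is $-f(\ze)(v,\al)\Phi((\al,\ze)\cup\mathbf u)$, and $[E_\al,v]=-(v,\al)E_\al$.

If $X=E_\ga$ and $(\ga,\al)\ge0$, there is no pole, and $\cD X=0$.

If $X=E_\ga$ and $(\ga,\al)=-1$, the singular factor is $\eps(\ga,\al)/(\ze-u)$, which equals $\eps(\al,\ga)/(u-\ze)$. At $u=\ze$ the other factors combine into $\Phi((\al+\ga,\ze)\cup\mathbf u)$, as required.

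Since the form on $Q$ is positive definite, the only remaining case is $X=E_{-\al}$. The expression is then
\[
-\frac{f(u)}{(u-\ze)^2}\prod_i\Bigl(\frac{u-u_i}{\ze-u_i}\Bigr)^{(\al,\ga_i)}\Phi(\mathbf u),
\]
and its residue is
\[
-\Bigl(f'(\ze)+f(\ze)\sum_i\frac{(\al,\ga_i)}{\ze-u_i}\Bigr)\Phi(\mathbf u).
\]
This is the insertion of $-f'\mathbf 1-f\al=\cD E_{-\al}$. The claim is proved.

Now let $\ze\in\Ga_p^\pm$. The boundary value $\langle X\rangle_+$ is computed with this contour moved slightly to the right of $\ze$, and $\langle X\rangle_-$ with it moved slightly to the left. Take a term of $\langle X\rangle_+$ with $k$ variables on this contour, and move them from right to left one at a time. There are no poles between these variables, because $(\al,\al)=2$. So each variable either arrives at the left contour or contributes its residue at $\ze$, and the residue applies $\cD$ to the inserted element. Exactly $j$ residues are taken in $\binom kj$ ways. The term carries the factor $1/k!$, and summation over $k$ gives
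\[
\langle X\rangle_+=\langle e^{\cD}X\rangle_- .
\]
By invariance of the form, $(E_\al,[E_\al,X])=0$. Hence $e^{\cD}X=gXg^{-1}+f'(\ze)(E_\al,X)\mathbf 1$. Dividing by $F_0$ and using $g^{-1}g_\ze=f'E_\al$, we get \eqref{e:Jjump}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:RHP}]
We solve the linear equation $Y_\ze=YJ$ in $G$, one component of $\bC\setminus\Ga$ after another. Begin with the right half-plane, or with the exterior of the largest circle. Since $J=O(\ze^{-2})$, this component carries a single-valued solution tending to $I$ at infinity.

Suppose that $Y$ has been constructed on the right side of a contour. It extends to a neighborhood of the contour, and by \eqref{e:Jjump} the function $Yg$ solves the equation with coefficient $J_+$ there. Continue it to the component on the left. If this component is an annulus, the continuation is single-valued because $Yg$ is. The jump conditions in \eqref{e:RHP} hold by construction.

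For lines, $g\to I$ at both ends of each line. Together with $J=O(\ze^{-2})$, this shows by induction that $Y\to I$ at both ends of each strip and at infinity in the left half-plane. Now integrate $Y_\ze=YJ$ from infinity: for lines along a vertical ray that does not cross the real axis, and for circles along a radius. Lemma \ref{l:asymp} gives first $Y=I+O(\ze^{-1})$, and then $Y=I+U\ze^{-1}+O(\ze^{-2})$. Each step of the construction is holomorphic and locally uniform in the parameters.

If $\widetilde Y$ is another solution, then $\widetilde YY^{-1}$ is entire and tends to $I$, so it equals $I$.
\end{proof}

\section{Lax pairs and their compatibility conditions}\label{s:Lax}

\subsection{}
Put $\Psi=Ye^{\te}$. For circles this is single-valued on $\bC\setminus(\Ga\cup\{0\})$, because $(\be,a)\in\bZ$ for every root $\be$. By \eqref{e:RHP},
\[
\Psi_+=\Psi_-\exp(E_{\pm\al_p})\qquad\text{on }\Ga_p^\pm .
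\]
These jumps depend neither on $\ze$ nor on the parameters. Hence the derivative of $\Psi$ in $\ze$ or in a parameter, multiplied on the right by $\Psi^{-1}$, has no jumps. By Cauchy's formula, the expansion of $Y$ at infinity may be differentiated in the parameters.

\begin{proof}[Proof of Theorem \ref{t:main}]
Part (a) follows from Proposition \ref{p:F} and Theorem \ref{t:RHP}. The cone $\cK$ is invariant under $r\mapsto r+\tau h$, so $U(r+\tau h)$ is defined and analytic for all real $\tau$.

Replace $r$ by $r+\tau h$ in \eqref{e:theta}. The function
\[
\cB=\Psi_\tau\Psi^{-1}=Y_\tau Y^{-1}-\ze\,YhY^{-1}
\]
is entire and equals $-\ze h-[U,h]+O(\ze^{-1})$ at infinity. Thus $\cB=-\ze h-[U,h]$. Since $Y_\tau Y^{-1}=U'\ze^{-1}+O(\ze^{-2})$, it follows that
\begin{equation}\label{e:YhY}
YhY^{-1}=h+[U,h]\,\ze^{-1}+U'\ze^{-2}+O(\ze^{-3}).
\end{equation}
The function
\[
\cA=\Psi_\ze\Psi^{-1}=Y_\ze Y^{-1}+Y\bigl(\ze^2h+2\ze s-r-\tau h\bigr)Y^{-1}
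\]
is also entire, and \eqref{e:YhY} determines its polynomial part. We obtain the Lax pair
\begin{equation}\label{e:Lax}
\Psi_\ze=\bigl(\ze^2h+\ze([U,h]+2s)+V\bigr)\Psi,\qquad
\Psi_\tau=-\bigl(\ze h+[U,h]\bigr)\Psi,
\end{equation}
where $V=U'+2[U,s]-r-\tau h$. The compatibility condition is $\cA_\tau-\cB_\ze=[\cB,\cA]$. At $\ze=0$ it reads $V'+h=[V,[U,h]]$, which is \eqref{e:PII}. This proves (b).

We have $(YhY^{-1},YhY^{-1})=(h,h)$. By \eqref{e:YhY}, the coefficient of $\ze^{-2}$ in this identity gives $2(h,U')+([U,h],[U,h])=0$. Finally, \eqref{e:grad} shows that $\frac d{d\tau}\log F(r+\tau h)=(h,U)$, and $F(r+\tau h)\to1$ as $\tau\to+\infty$. This proves (c).
\end{proof}

\subsection{}
For circles the singular points are $0$ and $\infty$.

\begin{proof}[Proof of Theorem \ref{t:poisson}]
By Proposition \ref{p:D}, $F_0=D(t)\ge e^{-t\ell_{mn}}>0$, so Theorem \ref{t:RHP} applies. Let $V=Y(0)hY(0)^{-1}$. The function
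\[
\cB=\Psi_t\Psi^{-1}=Y_tY^{-1}-\ze^{-1}YhY^{-1}
\]
is holomorphic for $\ze\ne0$, vanishes at infinity, and has a simple pole at $0$ with residue $-V$. So $\cB=-V/\ze$. Comparing the expansions at infinity gives $V=h-\dot U$. In the same way,
\[
\cA=\ze\Psi_\ze\Psi^{-1}=\ze\ell+[U,\ell]-a+t\ze^{-1}V .
\]
The compatibility condition is $\cA_t-\ze\cB_\ze=[\cB,\cA]$. Its coefficient of $\ze^{-1}$ is $t\dot V=[[U,\ell]-a,V]$, which is the first equation in \eqref{e:PIII}.

Rescaling all the integration variables shows that $F_0$ is invariant under $(\ell,t)\mapsto(c\ell,t/c)$, $c>0$. Hence $t\,\partial F_0/\partial t$ equals the derivative of $F_0$ in $\ell$ in the direction $\ell$. By \eqref{e:U} this derivative is $-(\ell,U)F_0$.
\end{proof}

\section{Applications: arbitrary thresholds}\label{s:appl}

\subsection{Two points}
Corollary \ref{c:two} concerns the thresholds $r_{11}=r_{22}=+\infty$, which lie outside $\cK$. We reach them by sweeping along the boundary of the cone.

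\begin{proof}[Proof of Corollary \ref{c:two}]
Let $\mathcal E=\{S_{12}\le b,\ S_{21}\le c\}$. For $\epsilon>0$ both $r^u$ and $r^u-\epsilon\omega$ lie in $\cK$, and
\[
F(r^u)-F(r^u-\epsilon\omega)=\Prob\{\mathcal E,\ u-\epsilon<S_{11}\le u,\ S_{22}\le b+c-u\}.
\]
Let $R$ and $1/\epsilon$ be positive integers, sum over $u\in\epsilon\bZ\cap(-R,R]$, and let $\epsilon\to0$. Since $F$ agrees on $\cK$ with an entire function, the left-hand side tends to $\int_{-R}^R\partial_\omega F(r^u)\,du$.

The variable $S_{12}$ has no atoms, so almost surely on $\mathcal E$
\[
S_{11}+S_{22}\le S_{12}+S_{21}<b+c .
\]
Thus the condition on $S_{22}$ holds automatically for small $\epsilon$, and the right-hand side tends to $\Prob\{\mathcal E,\ -R<S_{11}\le R\}$. The integrand is nonnegative, so we may let $R\to\infty$. It remains to use \eqref{e:grad} and \eqref{e:TW}.
\end{proof}

\subsection{Two starting points and up to four endpoints}
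Write a $2\times n$ array as the pair $(r_1,r_2)$ of its rows. Inequalities between rows are componentwise.

\begin{prop}\label{p:all}
Let $P$ be the $2\times n$ grid, $n\le4$, and let $r\in\bR^P$ be arbitrary. For $c\in\bR^n$ put $b_j(c)=c_j+\min_{l\le j}(r_{2l}-c_l)$. Then $(c,b(c))\in\cK$, and
\[
F(r)=\int_{c\le r_1}\frac{\partial^nF}{\partial r_{11}\cdots\partial r_{1n}}\bigl(c,b(c)\bigr)\,dc .
\]
\end{prop}
\begin{proof}
The condition $(c,b)\in\cK$ says that $b_j-c_j$ is nonincreasing in $j$, which proves the first claim. By Theorem \ref{t:main}(a) for a totally ordered ladder, the row $S_1$ has a density $\varrho$.

Fix $b$. On the open set of those $c$ for which $(c,b)$ is interior to $\cK$, the measure $\Prob\{S_1\in dc,\ S_2\le b\}$ has density $\partial^nF(c,b)$, where $\partial^n$ is the mixed derivative in the statement. So for almost every $c$, and all rational $b$ with $(c,b)$ interior to $\cK$,
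\[
\partial^nF(c,b)=\varrho(c)\Prob\{S_2\le b\mid S_1=c\}.
\]
Let $b$ tend to $b(c)$ from below through such points, taking $b_j$ close to $b_j(c)-j\epsilon$. We get
\[
\partial^nF(c,b(c))=\varrho(c)\Prob\{S_2<b(c)\mid S_1=c\}.
\]
Since $S_{2j}-S_{1j}$ is nonincreasing in $j$, on $\{S_1=c\}$ the events $\{S_2<b(c)\}$ and $\{S_2<r_2\}$ coincide. Integrate over $c\le r_1$ and use that the $S_{2j}$ have no atoms.
\end{proof}

Thus the solutions of \eqref{e:PII} of types $D_4$, $E_6$ and $E_8$ determine the complete joint law of the two processes $\cS(x_1,\cdot)$ and $\cS(x_2,\cdot)$ at two, three and four points.

\subsection{Concluding remarks}\label{ss:remarks}
The Gram matrices \eqref{e:gram} of the $3\times3$ and $2\times5$ grids are singular. In these lattices there are vectors $\ga\ne-\al$ of square length $2$ with $(\ga,\al)=-2$, and the residues in Lemma \ref{l:jump} no longer close up in a finite-dimensional Lie algebra. We do not know whether the corresponding distribution functions satisfy any algebraic differential equation.

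Our solution of \eqref{e:PII} is specified by its monodromy data \eqref{e:RHP}, or by its initial values \eqref{e:U}. We have not characterized it by asymptotics at $\tau=+\infty$ in the manner of Hastings and McLeod.

Finally, the jumps of $\Psi$ on the circles do not depend on $a$. For two admissible arrays the corresponding functions $\Psi$ therefore differ by a left factor which is a Laurent polynomial in $\ze$. This is a discrete Lax equation of the kind used in \cite{B}, \cite{BB}. It would be interesting to solve its compatibility condition explicitly and obtain discrete Painlev\'e equations of types $D$ and $E$ for these probabilities.

\begin{thebibliography}{BGW}

\bibitem[AvM]{AvM} M.~Adler and P.~van Moerbeke, {\it PDEs for the joint distributions of the Dyson, Airy and Sine processes}, Ann. Probab. {\bf 33} (2005).

\bibitem[BDJ]{BDJ} J.~Baik, P.~Deift and K.~Johansson, {\it On the distribution of the length of the longest increasing subsequence of random permutations}, J. Amer. Math. Soc. {\bf 12} (1999).

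\bibitem[BPS]{BPS} J.~Baik, A.~Prokhorov and G.~Silva, {\it Differential equations for the KPZ and periodic KPZ fixed points}, Comm. Math. Phys. {\bf 401} (2023).

\bibitem[BC]{BC} M.~Bertola and M.~Cafasso, {\it Riemann--Hilbert approach to multi-time processes: the Airy and the Pearcey cases}, Physica D {\bf 241} (2012).

\bibitem[Boa]{Boa} P.~Boalch, {\it $G$-bundles, isomonodromy, and quantum Weyl groups}, Int. Math. Res. Not. (2002).

\bibitem[B]{B} A.~Borodin, {\it Discrete gap probabilities and discrete Painlev\'e equations}, Duke Math. J. {\bf 117} (2003).

\bibitem[BB]{BB} A.~Borodin and D.~Boyarchenko, {\it Distribution of the first particle in discrete orthogonal polynomial ensembles}, Comm. Math. Phys. {\bf 234} (2003); arXiv:math-ph/0204001.

\bibitem[BGW]{BGW} A.~Borodin, V.~Gorin and M.~Wheeler, {\it Shift-invariance for vertex models and polymers}, Proc. London Math. Soc. {\bf 124} (2022); arXiv:1912.02957.

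\bibitem[BO]{BO} A.~Borodin and A.~Okounkov, {\it A Fredholm determinant formula for Toeplitz determinants}, Integral Equations Operator Theory {\bf 37} (2000).

\bibitem[BK]{BK} M.~Brion and S.~Kumar, {\it Frobenius splitting methods in geometry and representation theory}, Birkh\"auser, 2005.

\bibitem[Da]{Da} D.~Dauvergne, {\it Hidden invariance of last passage percolation and directed polymers}, Ann. Probab. {\bf 50} (2022).

\bibitem[DOV]{DOV} D.~Dauvergne, J.~Ortmann and B.~Vir\'ag, {\it The directed landscape}, Acta Math. {\bf 229} (2022); arXiv:1812.00309.

\bibitem[DS]{DS} D.~Dauvergne and F.~Syed, {\it Down-the-middle isometries for the Airy and KPZ sheets}, arXiv:2609.26902.

\bibitem[DV]{DV} D.~Dauvergne and B.~Vir\'ag, {\it The scaling limit of the longest increasing subsequence}, arXiv:2104.08210.

\bibitem[FK]{FK} I.~Frenkel and V.~Kac, {\it Basic representations of affine Lie algebras and dual resonance models}, Invent. Math. {\bf 62} (1980).

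\bibitem[Ga]{Gal} P.~Galashin, {\it Symmetries of stochastic colored vertex models}, Ann. Probab. {\bf 49} (2021).

\bibitem[J]{J} K.~Johansson, {\it Discrete orthogonal polynomial ensembles and the Plancherel measure}, Ann. of Math. {\bf 153} (2001).

\bibitem[Kac]{Kac} V.~Kac, {\it Infinite dimensional Lie algebras}, 3rd ed., Cambridge University Press, 1990.

\bibitem[Ke]{Kem} G.~Kempf, {\it On the collapsing of homogeneous bundles}, Invent. Math. {\bf 37} (1976).

\bibitem[KM]{KM} S.~Kharchev, A.~Marshakov, A.~Mironov, A.~Morozov and S.~Pakuliak, {\it Conformal matrix models as an alternative to conventional multi-matrix models}, Nuclear Phys. B {\bf 404} (1993).

\bibitem[Kn1]{Kn1} A.~Knutson, {\it Frobenius splitting, point-counting, and degeneration}, arXiv:0911.4941.

\bibitem[Kn2]{Kn2} A.~Knutson, {\it Schubert calculus and shifting of interval positroid varieties}, arXiv:1408.1261.

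\bibitem[Ok]{Ok} A.~Okounkov, {\it Infinite wedge and random partitions}, Selecta Math. {\bf 7} (2001).

\bibitem[On]{On} L.~Onsager, {\it Electrostatic interaction of molecules}, J. Phys. Chem. {\bf 43} (1939).

\bibitem[QR]{QR} J.~Quastel and D.~Remenik, {\it KP governs random growth off a 1-dimensional substrate}, Forum Math. Pi {\bf 10} (2022).

\bibitem[Ro]{Ro} C.~A.~Rodriguez, {\it Non-Abelian Hirota--Miwa equations for the KPZ universality class}, arXiv:2608.02772.

\bibitem[SMJ]{SMJ} M.~Sato, T.~Miwa and M.~Jimbo, {\it Holonomic quantum fields II: the Riemann--Hilbert problem}, Publ. RIMS {\bf 15} (1979).

\bibitem[Se]{Se} L.~Seccia, {\it Knutson ideals of generic matrices}, Proc. Amer. Math. Soc. {\bf 150} (2022); arXiv:2101.06496.

\bibitem[St]{St} B.~Sturmfels, {\it Gr\"obner bases and Stanley decompositions of determinantal rings}, Math. Z. {\bf 205} (1990).

\bibitem[TW1]{TW1} C.~Tracy and H.~Widom, {\it Level-spacing distributions and the Airy kernel}, Comm. Math. Phys. {\bf 159} (1994).

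\bibitem[TW2]{TW2} C.~Tracy and H.~Widom, {\it Random unitary matrices, permutations and Painlev\'e}, Comm. Math. Phys. {\bf 207} (1999).

\bibitem[TW3]{TW3} C.~Tracy and H.~Widom, {\it A system of differential equations for the Airy process}, Electron. Comm. Probab. {\bf 8} (2003).

\end{thebibliography}

\end{document}
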